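\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\wt}{\operatorname{wt}}

\title[Smooth Siegel boundaries]{The boundaries of Siegel disks in the complex quadratic H\'enon family can be smooth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yampolsky and Yang showed that the golden-mean Siegel disk of a strongly dissipative quadratic H\'enon map never has a $C^1$ boundary. We prove that smooth boundaries do occur in the H\'enon family, in two ways. For every value of the contracting multiplier, a dense set of rotation numbers gives Siegel disks bounded by $C^\infty$ Jordan curves. For a dense set of Jacobians of modulus one, the golden-mean Siegel disk itself has a $C^\infty$ boundary, and it lies in a Fatou component which is a smoothly bounded ball. Any bounded pseudoconvex complete Reinhardt domain can be prescribed in place of the ball.
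\end{abstract}

\maketitle

\section{Introduction}

After an affine change of coordinates which moves a fixed point to the origin, a complex quadratic H\'enon map takes the form
\[
H_{\mu,\nu}(x,y)=(x^2+(\mu+\nu)x-\mu\nu y,\;x),\qquad \mu\nu\neq0 .
\]
Here $\mu$ and $\nu$ are the multipliers at the origin, and $\mu\nu$ is the Jacobian. We take $\mu=e^{2\pi i\theta}$ with $\theta$ irrational, and $0<|\nu|\le1$. The map is \emph{dissipative} if $|\nu|<1$ and \emph{conservative} if $|\nu|=1$.

Write $K^+$ for the set of points with bounded forward orbit, $J^+$ for its boundary, and $K$ for the set of points with bounded full orbit. The set $K$ is bounded, locally uniformly in the parameters, and the forward iterates are uniformly bounded on compact subsets of $K^+$ (see \cite{FM, BS}).

In the absence of resonances there is an invertible formal power series $\Phi$, unique up to rescaling the variables, such that $\Phi(0)=0$ and
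\[
H_{\mu,\nu}\circ\Phi(z,w)=\Phi(\mu z,\nu w).
\]
Let $r$ be the radius of convergence of $\phi(z):=\Phi(z,0)$. If $r>0$, then $\Delta:=\phi(\D_r)$ is the \emph{Siegel disk}, and $\partial\Delta:=\overline\Delta\setminus\Delta$ is its boundary. In the dissipative case, $\Delta$ attracts the \emph{Siegel cylinder} $\Phi(\D_r\times\C)$. In the conservative case, if $\Phi$ converges near $0$, then the origin lies in a component $\Omega$ of the interior of $K^+$, called the \emph{Siegel domain}. It is biholomorphic to a Reinhardt domain \cite{BBD, BS}.

The starting point of this paper is the following result.

\begin{thm}[\cite{GaRY, YY}]\label{thm:known}
Let $\theta_*=(\sqrt5-1)/2$ and $\mu_*=e^{2\pi i\theta_*}$. For all sufficiently small $\nu\ne0$, the Siegel disk of $H_{\mu_*,\nu}$ is bounded by a Jordan curve, and this curve is not $C^1$-smooth.
\end{thm}

The first assertion is due to Gaidashev, Radu and Yampolsky, and the second to Yampolsky and Yang. Both are proved by renormalization, as is the later work \cite{Ya} on the geometry of these curves.

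Theorem \ref{thm:known} leaves open whether a Siegel disk of a H\'enon map can have a smooth boundary at all. In one variable, smooth examples were found by P\'erez-Marco \cite{PM} for germs, and by Avila, Buff and Ch\'eritat for quadratic polynomials \cite{ABC1} and for general families \cite{ABC2}. For polynomials, their rotation numbers are never Diophantine \cite{Gh}. We show that smooth boundaries occur for every strength of dissipation. In the conservative case they occur even in the golden-mean family of Theorem \ref{thm:known}.

\medskip\noindent
{\bf Main Theorem.} {\it
\begin{enumerate}
\item Let $0<|\nu|<1$. For a dense set of $\theta\in\R$, the map $H_{e^{2\pi i\theta},\nu}$ has a Siegel disk, and $\phi$ extends to a $C^\infty$ embedding of $\overline{\D}_r$. In particular, $\partial\Delta$ is a $C^\infty$ Jordan curve.
\item Let $D\subset\C^2$ be a bounded pseudoconvex complete Reinhardt domain. For a dense set of $\nu$ in the unit circle, $H_{\mu_*,\nu}$ has a Siegel domain $\Omega$, and there is a linearizing biholomorphism $D\to\Omega$ with constant Jacobian. It extends to a homeomorphism $\overline D\to\overline\Omega$, and all of its derivatives extend continuously to $\overline D$. The golden-mean Siegel disk is the image of $D\cap\{w=0\}$, and is bounded by a $C^\infty$ Jordan curve.
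\end{enumerate}}
\medskip

Part (1) holds in any degree, and with any prescribed subexponential decay of the Taylor coefficients of $\phi(rz)$; see Theorem \ref{thm:diss}. If $D$ is the ball, then part (2) gives a Fatou component with a $C^\infty$ strictly pseudoconvex boundary. Thus $J^+$ can contain a smooth $3$-sphere, although it is never smooth as a whole \cite{BK}. Bedford \cite[Problem 3]{Be} asked for a proof that the bidisk is never the linearization domain of a Siegel domain. Part (2) shows that it can be.

The parameters are obtained by successive approximation and are not explicit. In part (1) we follow the scheme of \cite{ABC1, ABC2}: the radius $r$ is lowered infinitely many times, by means of semicontinuity and an intermediate value argument. The perturbation results behind that scheme use one-dimensional tools. We replace them with Proposition \ref{prop:cont}, which combines one averaging step with the classical Newton method.

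In part (2) a whole domain has to be controlled. We cut it in a prescribed direction by moving $\nu$ towards a resonance $\mu_*^a\nu^b=1$, halving the distance at each step. A transcendence measure for $\mu_*$ shows that the cut appears after polynomially many steps, before the rest of the domain is affected.

\section{Review of linearization theory}

This section collects classical material. We include proofs where we need to know how the constants depend on the data.

\subsection{Formal linearization}
We use the maximum norm on $\C^2$, and write $e_1,e_2$ for the standard basis. For $\zeta=(z,w)$ and $k=(m,n)$, put $\zeta^k:=z^mw^n$ and $|k|:=|m|+|n|$. A subset of $\C^2$ is \emph{complete} if, together with $(z,w)$, it contains all $(z',w')$ with $|z'|\le|z|$ and $|w'|\le|w|$. A holomorphic map on a Reinhardt domain containing $0$ is the sum of its Taylor series. A complete Reinhardt domain is pseudoconvex if and only if it is logarithmically convex.

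\begin{defn}
Let $I\subset\R$ be a compact interval. A family $(f_t)_{t\in I}$ of polynomial automorphisms of $\C^2$ of bounded degree is \emph{admissible} if:
\begin{enumerate}
\item its coefficients are Lipschitz functions of $t$;
\item $f_t(\zeta)=L_t\zeta+O(|\zeta|^2)$, where $L_t=\operatorname{diag}(\mu_t,\nu_t)$ and $0<|\nu_t|\le|\mu_t|=1$;
\item there is $R>0$ such that, for all $t$, the bounded full orbits of $f_t$ lie in $\{|\zeta|\le R\}$.
\end{enumerate}
\end{defn}

For $\mu\ne\nu$, the substitution
\begin{equation}\label{eq:coord}
x=z+w,\qquad y=z/\mu+w/\nu
\end{equation}
diagonalizes the linear part of $H_{\mu,\nu}$. Hence both families in the Main Theorem are locally admissible, away from $\nu=\mu$.

The \emph{divisors} of $L=\operatorname{diag}(\mu,\nu)$ are
\[
d_{k,1}:=\mu^m\nu^n-\mu,\qquad d_{k,2}:=\mu^m\nu^n-\nu,
\]
where $k=(m,n)$, $m,n\ge0$ and $|k|\ge2$. For $0<\gamma\le1$, we call $L$ \emph{$\gamma$-Diophantine} if $|d_{k,j}|\ge\gamma|k|^{-3}$ for all $k$ and $j$.

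A parameter $t$ is \emph{non-resonant} if no divisor of $L_t$ vanishes. In that case there is a unique formal series $\Phi_t=\sum\Phi_{t,k}\zeta^k$, tangent to the identity, with $f_t\circ\Phi_t=\Phi_t\circ L_t$. Each coefficient $\Phi_{t,k}$ involves finitely many divisors, so it is continuous in $t$ near a non-resonant parameter. Since $f_t$ has constant Jacobian, the series $\det D\Phi_t$ is $L_t$-invariant. By non-resonance,
\begin{equation}\label{eq:det}
\det D\Phi_t\equiv1 .
\end{equation}

Let $\cD_t$ be the open domain of convergence of $\Phi_t$, and let $r(t)$ be the radius of convergence of $\phi_t:=\Phi_t(\cdot,0)$. By Siegel's theorem (see \cite{Ar}), $\cD_t\neq\emptyset$ if $L_t$ is $\gamma$-Diophantine. The images of invariant circles and tori consist of bounded orbits. Therefore
\begin{equation}\label{eq:bounded}
|\phi_t|\le R\ \text{ on }\D_{r(t)},\qquad\text{and}\qquad |\Phi_t|\le R\ \text{ on }\cD_t\ \text{ if }|\nu_t|=1 .
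\end{equation}

\begin{lem}[cf. \cite{BS, LRT}]\label{lem:cyl}
If $t$ is non-resonant and $|\nu_t|<1$, then $\cD_t=\D_{r(t)}\times\C$.
\end{lem}

\begin{proof}
We drop the index $t$ and assume that $r>0$. We have
\begin{equation}\label{eq:tangent}
Df(\phi(z))\,\phi'(z)=\mu\,\phi'(\mu z).
\end{equation}
So the zero set of $\phi'$ is invariant under an irrational rotation, and hence empty. Choose a holomorphic $v_0:\D_r\to\C^2$ with $\det(\phi',v_0)\equiv1$. As $\det Df=\mu\nu$, there is a holomorphic function $T$ such that
\[
Df(\phi(z))\,v_0(z)=\nu v_0(\mu z)+T(z)\phi'(\mu z).
\]
Put $\tau(z):=-\mu^{-1}\sum_{j\ge0}(\nu/\mu)^jT(\mu^jz)$ and $v:=v_0+\tau\phi'$. Then $Df(\phi(z))v(z)=\nu v(\mu z)$ and $v(0)=e_2$.

The map $\Psi(z,w):=\phi(z)+wv(z)$ is locally invertible along $\{w=0\}$. Thus $f\circ\Psi=\Psi\circ F$ near $\D_r\times\{0\}$, where $F=L+O(w^2)$. Fix $\rho<r$. If $(z,w)$ is close to $\overline\D_\rho\times\{0\}$, then its $F$-orbit stays close to this set, and its $j$th point has second coordinate $O(|\nu|^j|w|)$. Hence
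\[
L^{-j-1}F^{j+1}-L^{-j}F^j=O(|\nu|^j|w|^2).
\]
So $L^{-j}F^j$ converges to a map $\chi=\id+O(w^2)$ with $\chi\circ F=L\circ\chi$. By uniqueness, $\Phi=\Psi\circ\chi^{-1}$, and this map is holomorphic near $\overline\D_\rho\times\{0\}$. The formula $\Phi=f^{-j}\circ\Phi\circ L^j$ extends it to $\D_\rho\times\C$.
\end{proof}

\subsection{The Newton method}
Fix a non-empty compact complete set $X$. For $0<s\le1$, let $X_s$ be its open $s$-neighbourhood, and let $\|\cdot\|_s$ be the supremum norm on $X_s$. The set $X_s$ is the union of the polydisks centered at $0$ with radii $(|z|+s,|w|+s)$, where $(z,w)\in X$. Consequently, for $g=\sum g_k\zeta^k$ and $0<\delta<s$,
\begin{equation}\label{eq:cauchy}
|g_k|\,\|\zeta^k\|_s\le\|g\|_s,\qquad \|\zeta^k\|_{s-\delta}\le e^{-c\delta|k|}\|\zeta^k\|_s ,
\end{equation}
where $c>0$ depends only on $X$.

Let $L=\operatorname{diag}(\mu,\nu)$, with $|\mu|,|\nu|\le1$, be $\gamma$-Diophantine. Note that $L(X_s)\subset X_s$. For a map $g=\sum g_{k,j}\zeta^ke_j$ with $g=O(|\zeta|^2)$, define
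\[
\cS g:=\sum_{k,j}\frac{g_{k,j}}{d_{k,j}}\,\zeta^ke_j .
\]
Then $\xi=\cS g$ solves $\xi\circ L-L\xi=g$. By \eqref{eq:cauchy}, there is $C_1=C_1(X)$ such that
\begin{equation}\label{eq:cohom}
\|\cS g\|_{s-\delta}\le C_1\gamma^{-1}\delta^{-5}\|g\|_s .
\end{equation}
In the next two lemmas $g=O(|\zeta|^2)$, and conjugacy equations are understood as identities of germs at $0$.

\begin{lem}\label{lem:step}
Let $3\delta<s$ and $\xi=\cS g$. Suppose that $\|g\|_s\le\delta$ and $\|\xi\|_{s-\delta}\le\delta/2$. Then $(L+g)\circ(\id+\xi)=(\id+\xi)\circ(L+\tilde g)$, where $\tilde g=O(|\zeta|^2)$ is holomorphic on $X_{s-3\delta}$ and
\[
\|\tilde g\|_{s-3\delta}\le2\delta^{-1}\|g\|_s\|\xi\|_{s-\delta}.
\]
\end{lem}

\begin{proof}
For $\zeta\in X_{s-3\delta}$, the value $y=\tilde g(\zeta)$ has to satisfy
\[
y=\big[g(\zeta+\xi(\zeta))-g(\zeta)\big]-\big[\xi(L\zeta+y)-\xi(L\zeta)\big].
\]
By the Cauchy estimates, the first bracket has norm at most $\delta^{-1}\|g\|_s\|\xi\|_{s-\delta}\le\delta/2$. The second vanishes at $y=0$ and is $\frac12$-Lipschitz on $\{|y|\le\delta\}$. So there is a unique solution in this ball. It is holomorphic in $\zeta$, and its norm is at most twice that of the first bracket.
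\end{proof}

The point of the following form of Siegel's theorem is that the smallness condition is linear in $\gamma$.

\begin{lem}\label{lem:siegel}
There is $c_0=c_0(X)>0$ such that the following holds. If $\delta<s$ and $\|g\|_s\le c_0\gamma\delta^6$, then there is a holomorphic map $h:X_{s-\delta}\to X_s$, tangent to the identity, with $(L+g)\circ h=h\circ L$.
\end{lem}

\begin{proof}
Let $\delta_n:=2^{-n}\delta/6$, $s_0:=s$ and $s_{n+1}:=s_n-3\delta_n$, so that $s_n$ decreases to $s-\delta$. Starting from $g^{(0)}:=g$, put
\[
\xi_n:=\cS g^{(n)},\qquad \eta_n:=\gamma^{-1}\delta_n^{-6}\|g^{(n)}\|_{s_n}.
\]
By \eqref{eq:cohom}, $\|\xi_n\|_{s_n-\delta_n}\le C_1\eta_n\delta_n$. If $\eta_n$ is small, then Lemma \ref{lem:step} produces $g^{(n+1)}$, with $\eta_{n+1}\le128C_1\eta_n^2$. Since $\eta_0\le6^6c_0$, for small $c_0$ the process continues indefinitely and $\eta_n\to0$.

The map $(\id+\xi_0)\circ\dots\circ(\id+\xi_n)$ sends $X_{s-\delta}$ into $X_{s-2\delta_0}$, and conjugates $L+g^{(n+1)}$ to $L+g$. Let $h$ be the limit of a convergent subsequence of these maps.
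\end{proof}

\subsection{Arithmetic}
Write $\langle x\rangle$ for the distance from $x\in\R$ to $\Z$. The golden mean satisfies
\begin{equation}\label{eq:golden}
\langle m\theta_*\rangle\ge\frac1{3|m|}\qquad\text{for all integers }m\ne0 .
\end{equation}

\begin{lem}\label{lem:dioph}
Let $\alpha\in\R$. Every interval of length $\eps\le1$ contains a point $t$ such that
\[
\langle m\alpha+nt\rangle\ge\frac{\eps}{50\,(|m|+|n|)^{3}}\qquad\text{for all }m,n\in\Z\text{ with } n\ne0 .
\]
\end{lem}

\begin{proof}
Denote the right-hand side by $\eta_{m,n}$. The inequality fails on at most $|n|\eps+2$ intervals of length at most $2\eta_{m,n}/|n|$. Their total length is at most $6\eta_{m,n}$, and $\sum 6\eta_{m,n}<\eps$.
\end{proof}

The \emph{length} $\|W\|_1$ of a Laurent polynomial $W$ is the sum of the moduli of its coefficients. The number $\mu_*=(-1)^{\sqrt5-1}$ is transcendental by the Gelfond--Schneider theorem. We need a weak form of Gelfond's transcendence measure for such numbers.

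\begin{thm}[\cite{Ge}; see also \cite{Wa}]\label{thm:gelfond}
There is $A_0>0$ such that every non-zero polynomial $W$ with integer coefficients satisfies
\[
\log|W(\mu_*)|\ge-\big(2+\deg W+\log\|W\|_1\big)^{A_0}.
\]
\end{thm}

\section{Proof of Main Theorem}

\subsection{Preliminaries}
We will change the parameter by $\eps$, and arrive at multipliers whose Diophantine constant is only of order $\eps$. This is too large a perturbation for Lemma \ref{lem:siegel}. However, it suffices to check that the first correction is small.

\begin{prop}\label{prop:cont}
Fix an admissible family, a non-empty compact complete set $X$, and numbers $M>0$ and $0<\gamma_0\le1$. There is $C_0>1$ with the following property. Let $0<5\delta<s\le1$ and $0<\eps\le\delta^4/C_0$. Suppose that $t$ is non-resonant, $X_s\subset\cD_t$ and $\|\Phi_t\|_s\le M$. Suppose that $|t'-t|\le\eps$ and that $L_{t'}$ is $\gamma_0\eps$-Diophantine. Define germs $g=O(|\zeta|^2)$ and $E$ by
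\[
\Phi_t^{-1}\circ f_{t'}\circ\Phi_t=L_{t'}+g,\qquad E:=(D\Phi_t\circ L_t)^{-1}\cdot\big((f_{t'}-f_t)\circ\Phi_t\big).
\]
\begin{enumerate}
\item The germ $g$ extends holomorphically to $X_{s-\delta}$, and
\[
\|g\|_{s-\delta}\le C_0\eps\delta^{-1},\qquad \|g-(L_t-L_{t'})-E\|_{s-\delta}\le C_0\eps^2\delta^{-5}.
\]
\item Define $\cS$ using the divisors of $L_{t'}$. If $\|\cS g\|_{s-2\delta}\le\delta^8/C_0$, then $X_{s-5\delta}\subset\cD_{t'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Below, $C$ and $C'$ depend only on the fixed data, and $C_0$ is chosen large compared with them.

On $X_{s-\delta/2}$ we have $|D\Phi_t|\le C\delta^{-1}$ and $|D^2\Phi_t|\le C\delta^{-2}$. By \eqref{eq:det}, also $|(D\Phi_t)^{-1}|\le C\delta^{-1}$ there. Hence $\|E\|_{s-\delta}\le C'\eps\delta^{-1}$.

Let $\zeta\in X_{s-\delta}$ and $B:=D\Phi_t(L_t\zeta)$. The equation $\Phi_t(L_t\zeta+y)=f_{t'}(\Phi_t(\zeta))$ can be written as
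\[
y=E(\zeta)-B^{-1}\big(\Phi_t(L_t\zeta+y)-\Phi_t(L_t\zeta)-By\big).
\]
On the ball $\{|y|\le2C'\eps\delta^{-1}\}$, the last term has norm at most $C\eps^2\delta^{-5}$ and Lipschitz constant at most $C\eps\delta^{-4}\le\frac12$. So there is a unique solution $y(\zeta)$ in this ball, and it is holomorphic. Since $g=L_t-L_{t'}+y$, this proves (1), with $C$ in place of $C_0$.

Under the hypothesis of (2), Lemma \ref{lem:step} applies on $X_{s-\delta}$ and gives
\[
\|\tilde g\|_{s-4\delta}\le2C\eps\delta^{6}/C_0\le c_0\gamma_0\eps\delta^6 .
\]
Lemma \ref{lem:siegel} now provides a linearization $h:X_{s-5\delta}\to X_{s-4\delta}$ of $L_{t'}+\tilde g$. By uniqueness, $\Phi_{t'}=\Phi_t\circ(\id+\cS g)\circ h$. This map is holomorphic on $X_{s-5\delta}$.
\end{proof}

\subsection{Smooth Siegel disks of dissipative maps}
In this subsection, $(f_t)$ is any admissible family with $\mu_t=e^{2\pi it}$ and $|\nu_t|<1$. All parameters are taken in the interior of $I$. The non-resonant parameters are the irrational ones. For rational $t$ we set $r(t):=0$.

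\begin{lem}\label{lem:usc}
The function $r$ is upper semicontinuous.
\end{lem}

\begin{proof}
Suppose that $t_j\to t$ and $r(t_j)\ge\rho>0$. By \eqref{eq:bounded}, a subsequence of $\phi_{t_j}$ converges on $\D_\rho$ to a map $\phi$ with $\phi(0)=0$, $\phi'(0)=e_1$ and $f_t(\phi(z))=\phi(\mu_tz)$.

If $t=p/q$, then $f_t^q$ fixes every point of the infinite set $\phi(\D_\rho)$. This is impossible, since the fixed points of $f_t^q$ form a bounded algebraic set. So $t$ is irrational, $\phi=\phi_t$, and $r(t)\ge\rho$.
\end{proof}

The next statement requires no arithmetic condition on $t$.

\begin{prop}\label{prop:lsc}
If $r(t)>\rho>0$, then there are parameters $t'<t$, arbitrarily close to $t$, with $r(t')>\rho$.
\end{prop}

\begin{proof}
Let $X:=\overline\D_\rho\times\{0\}$. Fix $s\le1$ with $\rho+s<r(t)$, and put $\delta:=s/6$. By Lemma \ref{lem:cyl}, $\Phi_t$ is holomorphic and bounded on $X_s$.

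For small $\eps$, choose $t'\in[t-\eps,t-\eps/2]$ by Lemma \ref{lem:dioph}, with $\alpha=0$. Write $L_{t'}=\operatorname{diag}(\mu,\nu)$. The divisors $\mu^m-\mu$ and $\nu(\mu^m-1)$ are controlled by that lemma. Every other divisor has modulus at least $|\nu|(1-|\nu|)$. So $L_{t'}$ is $\gamma_0\eps$-Diophantine, with $\gamma_0$ independent of $\eps$.

By Proposition \ref{prop:cont}(1) and \eqref{eq:cauchy},
\[
\|\cS g\|_{s-2\delta}\le C_0\delta^{-1}\sum_{k,j}\frac{\eps}{|d_{k,j}(t')|}\,e^{-c\delta|k|}.
\]
As $\eps\to0$, each term tends to zero, because $d_{k,j}(t')\to d_{k,j}(t)\neq0$. The terms are also bounded by the summable quantities $\gamma_0^{-1}|k|^3e^{-c\delta|k|}$. Hence the sum tends to zero. For small $\eps$, Proposition \ref{prop:cont}(2) gives $r(t')\ge\rho+\delta$.
\end{proof}

The rest of this subsection is the argument of \cite{ABC1, ABC2}.

\begin{lem}\label{lem:ivt}
If $r(t)>\rho>0$, then there are parameters $t'$, arbitrarily close to $t$, with $r(t')=\rho$.
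\end{lem}

\begin{proof}
Take a rational $p/q<t$ close to $t$. By Lemma \ref{lem:usc}, there is a smallest $t'\in[p/q,t]$ with $r(t')\ge\rho$. We have $t'>p/q$, so Proposition \ref{prop:lsc} rules out $r(t')>\rho$.
\end{proof}

\begin{thm}\label{thm:diss}
Let $0<\rho<r(\theta_0)$, and let $\omega_n\ge1$ be a sequence with $\omega_n^{1/n}\to1$. There are parameters $\theta$, arbitrarily close to $\theta_0$, such that $r(\theta)=\rho$, the map $\phi_\theta=\sum\phi_{\theta,n}z^n$ extends to a $C^\infty$ embedding of $\overline\D_\rho$, and
\[
\|\phi_\theta\|_\omega:=\sum_n\omega_n|\phi_{\theta,n}|\rho^n<\infty .
\]
\end{thm}

\begin{proof}
We may assume that $\omega_n\ge e^{\sqrt n}$. If $r(t)\ge\rho'>\rho$, then $|\phi_{t,n}|\le R(\rho')^{-n}$ by \eqref{eq:bounded}. By dominated convergence, $t\mapsto\phi_t$ is therefore continuous in the norm $\|\cdot\|_\omega$ on the set $\{r\ge\rho'\}$.

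Let $\rho_j$ decrease strictly to $\rho$, with $\rho_0=r(\theta_0)$. Let $I_0$ be a small compact interval centered at $\theta_0$. Given $\theta_{j-1}$ and $I_{j-1}$, Lemma \ref{lem:ivt} provides $\theta_j$ in the interior of $I_{j-1}$ with
\[
r(\theta_j)=\rho_j\qquad\text{and}\qquad\|\phi_{\theta_j}-\phi_{\theta_{j-1}}\|_\omega\le2^{-j}.
\]
Lemma \ref{lem:usc} provides a compact interval $I_j\subset I_{j-1}$, centered at $\theta_j$ and of length at most $2^{-j}$, on which $r<\rho_{j-1}$.

Let $\theta:=\lim\theta_j$. Then $r(\theta)\ge\rho$ by Lemma \ref{lem:usc}, and $r(\theta)\le\rho$ because $\theta$ lies in every $I_j$. In particular $\theta$ is irrational, so the coefficients of $\phi_{\theta_j}$ converge to those of $\phi_\theta$. Thus $\|\phi_\theta\|_\omega<\infty$, and $\phi_\theta$ is $C^\infty$ on $\overline\D_\rho$.

If $\phi_\theta'$ vanished at a point, then by \eqref{eq:tangent} it would vanish on a circle centered at $0$, and hence at $0$. So $\phi_\theta$ is an immersion. If $\phi_\theta(z)=\phi_\theta(z')$, then iteration and continuity give $\phi_\theta(\tau z)=\phi_\theta(\tau z')$ whenever $|\tau|=1$. Comparing the first Fourier coefficients in $\tau$, we get $z=z'$.
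\end{proof}

By Siegel's theorem, the parameters $\theta_0$ with $r(\theta_0)>0$ are dense. This proves part (1) of the Main Theorem.

\subsection{The size of a resonant coefficient}
From now on, $f_t$ is the map $H_{\mu,\nu}$ in the coordinates \eqref{eq:coord}, with $\mu=\mu_*$ and $\nu=e^{2\pi it}\ne\mu_*$.

A \emph{resonance} is a triple $(a,b,t^*)$, where $a\ge2$ and $b$ are coprime integers, either $b\ge2$ or $b=-1$, and $a\theta_*+bt^*\in\Z$. Its \emph{order} is $N:=a+|b|$. We put $k^*:=(a,b+1)$, so that $d_{k^*,2}$ vanishes at $t^*$.

\begin{prop}\label{prop:pole}
There is an integer $A\ge1$ such that the following holds for every resonance of sufficiently large order $N$. If $t$ is non-resonant and $|t-t^*|\le2^{-N^A}$, then $|\Phi_{t,k^*}|\ge e^{N^2}$.
\end{prop}

\begin{proof}
Let $u=\sum u_k\zeta^k$ be the sum of the two components of $\Phi_t$, that is, its $x$-coordinate. It satisfies
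\[
u\circ L_t+\mu\nu\,u\circ L_t^{-1}-(\mu+\nu)u=u^2 .
\]
Hence $u_0=0$, $u_{e_1}=u_{e_2}=1$, and for $k=(m,n)$ with $|k|\ge2$,
\[
B_ku_k=\sum_{k'+k''=k}u_{k'}u_{k''},\qquad B_k:=\mu^m\nu^n+\mu^{1-m}\nu^{1-n}-\mu-\nu .
\]
Iterating this recursion, we obtain
\begin{equation}\label{eq:trees}
B_{k^*}u_{k^*}=\sum_{T}\ \prod_{v}B_{k(v)}^{-1}.
\end{equation}
Here $T$ runs over the planar rooted binary trees whose leaves are labelled by $e_1$ or $e_2$, with labels adding up to $k^*$. The product runs over the $|k^*|-2$ vertices $v$ other than the root and the leaves, and $k(v)$ is the sum of the labels of the leaves descending from $v$. Each $k(v)$ belongs to the set
\[
\Lambda:=\{k:\ 0\le k\le k^*\text{ coordinatewise},\ |k|\ge2,\ k\ne k^*\}.
\]

\emph{Step 1: the sum \eqref{eq:trees} is not identically zero on the curve $\mu^a\nu^b=1$.} Regard $\mu$ and $\nu$ as variables, and substitute $\mu=\lambda^{-b}$, $\nu=\lambda^a$. With $\wt(k):=an-bm$, we get
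\[
B_k=\lambda^{\wt(k)}+\lambda^{a-b-\wt(k)}-\lambda^{-b}-\lambda^a .
\]
We have $\wt(k)\in\{-b,a\}$ only if $k-e_1$ or $k-e_2$ is a multiple of $(a,b)$. This does not happen for $k\in\Lambda$.

Call $k\in\Lambda$ \emph{balanced} if $-b<\wt(k)<a$. If $k$ is balanced, then the lowest order term of $B_k$ is $-\lambda^{-b}$. Otherwise, the lowest order term has exponent less than $-b$. Expand \eqref{eq:trees} in a Laurent series at $\lambda=0$. Up to sign, the coefficient of $\lambda^{b(|k^*|-2)}$ is the number of trees in which every $k(v)$ is balanced. So it suffices to find one such tree.

If $b=-1$, then $\Lambda=\{(m,0):1<m<a\}$, and every tree will do. If $b\ge2$, we attach one leaf at a time. Start with $k=e_1$. Add $e_2$ when $\wt(k)<0$, and add $e_1$ when $\wt(k)>0$. After each addition, $-b<\wt(k)<a$. Since $\wt(k)\equiv-b|k|$ modulo $a+b$, the weight first vanishes when $|k|=a+b$, and then $k=(a,b)$. Adding a last leaf $e_2$ completes the tree.

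\emph{Step 2: the lower bound.} Let $\Pi:=\prod_{k\in\Lambda}B_k^N$. Multiplying \eqref{eq:trees} by $\Pi$ gives
\begin{equation}\label{eq:W}
\Pi\,B_{k^*}u_{k^*}=W(\mu,\nu),
\end{equation}
where $W$ is a Laurent polynomial with integer coefficients. There are at most $(N+1)^2$ elements in $\Lambda$ and at most $8^{N+1}$ trees. Each $B_k$ has length at most $4$. So for large $N$, the exponents in $W$ have modulus at most $N^5$, and $\|W\|_1,\|\Pi\|_1\le e^{N^4}$.

By Step 1, $W_1(\lambda):=W(\lambda^{-b},\lambda^a)$ is not zero. Define $W_2$ by
\[
W_2(\lambda^{-b})=\prod_{\tau^{|b|}=1}W_1(\tau\lambda).
\]
Then $W_2$ is a non-zero Laurent polynomial with integer coefficients. Its exponents have modulus at most $N^6$, and $\|W_2\|_1\le e^{N^5}$.

Since $a$ and $b$ are coprime, $(\mu_*,e^{2\pi it^*})=(\lambda^{-b},\lambda^a)$ for some $\lambda$ on the unit circle. At this $\lambda$, every factor in the product has modulus at most $e^{N^4}$. Theorem \ref{thm:gelfond} therefore gives an integer $A\ge6$, depending only on $A_0$, such that for large $N$,
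\[
|W(\mu_*,e^{2\pi it^*})|\ge e^{-N^5}|W_2(\mu_*)|\ge 2e^{-N^{A-1}} .
\]
The function $t\mapsto W(\mu_*,e^{2\pi it})$ has Lipschitz constant at most $2\pi N^5e^{N^4}$. So its modulus is at least $e^{-N^{A-1}}$ when $|t-t^*|\le2^{-N^A}$. Since $B_{k^*}$ vanishes at $t^*$, for such $t$ we also have $|B_{k^*}|=O(N2^{-N^A})$. Now \eqref{eq:W} gives $|u_{k^*}|\ge2e^{N^2}$ for large $N$.
\end{proof}

\subsection{Cutting the domain of convergence}
Call a parameter $t$ \emph{good} if, for some $\gamma>0$,
\[
\langle m\theta_*+nt\rangle\ge\gamma|\ell|^{-3}\qquad\text{for all }\ell=(m,n)\in\Z^2\setminus\{0\}.
\]
If $k-e_j=(m,n)$, then $|d_{k,j}|\ge4\langle m\theta_*+nt\rangle$. So $\cD_t\ne\emptyset$ for good $t$. By Lemma \ref{lem:dioph} and \eqref{eq:golden}, good parameters are dense.

\begin{prop}\label{prop:cut}
Let $X$ be the closure of a bounded pseudoconvex complete Reinhardt domain. Let $\sigma$ be a good parameter in the interior of $I$, with $X\subset\cD_\sigma$. Let $P=(P_1,P_2)\notin X$, where $P_1>0$ and $P_2\ge0$. Then there are $s>0$ and good parameters $t$, arbitrarily close to $\sigma$, such that $X_{s/2}\subset\cD_t$ and
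\begin{equation}\label{eq:violate}
|\Phi_{t,k}|\,P^k>R\qquad\text{for some }k .
\end{equation}
\end{prop}

When $P_2=0$, the condition \eqref{eq:violate} concerns only the indices $k=(m,0)$, with $P^k=P_1^m$.

\begin{proof}
Choose $Q=(1-\eta)P\notin X$ with $\eta>0$ small. Below, $C$ and $c$ denote positive constants which do not depend on the integers $N$ and $i$.

\emph{Step 1: choice of a resonance.} Given $(a,b)$, call an index $(k,j)$ \emph{resonant} if $k-e_j$ is a multiple of $(a,b)$. We claim that there are $0<s\le1$ with $X_s\subset\cD_\sigma$, a number $\kappa<1$, and resonances of arbitrarily large order $N$, such that $|t^*-\sigma|\le C/N$ and
\begin{equation}\label{eq:gain}
\|\zeta^k\|_s\le C\kappa^NQ^k\qquad\text{for all resonant }(k,j).
\end{equation}

Suppose first that $P_2>0$. The logarithmic image of $X$ is closed, convex, bounded above, and stable under decreasing the coordinates. So it is strictly separated from $\log Q$ by a linear form with non-negative coefficients. After a small perturbation, both coefficients are positive. By continuity, there are $s>0$, $\kappa<1$ and an open interval of values $\alpha\in(0,1)$ such that
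\[
\sup_{X_s}|z|^\alpha|w|^{1-\alpha}\le\kappa\,Q_1^\alpha Q_2^{1-\alpha}.
\]
Take large coprime $a$ and $b$ with $a/(a+b)$ in this interval. Then take $t^*$ within $1/b$ of $\sigma$ with $a\theta_*+bt^*\in\Z$. The resonant indices have $k=e_j+p\,(a,b)$ with $p\ge1$, and \eqref{eq:gain} follows.

Suppose now that $P_2=0$. Then $Q_1>\max_X|z|$, and we choose $s$ so that $\kappa:=(\max_X|z|+s)/Q_1<1$. By Chebyshev's theorem on inhomogeneous approximation, $\langle a\theta_*-\sigma\rangle\le3/a$ for infinitely many $a>0$. Take such an $a$, take $b=-1$, and let $t^*$ be the point of $a\theta_*+\Z$ nearest to $\sigma$. The only resonant index is $k=(a,0)$, $j=2$, and it satisfies \eqref{eq:gain}.

\emph{Step 2: the other divisors.} Suppose that $\ell=(m,n)$ is not a multiple of $(a,b)$. By \eqref{eq:golden},
\[
|b|\,\langle m\theta_*+nt^*\rangle\ge\langle(mb-na)\theta_*\rangle\ge\frac1{3N|\ell|}.
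\]
Since $\sigma$ is good, we also have $\langle m\theta_*+nt^*\rangle\ge c|\ell|^{-3}-C|\ell|/N$. Use the first bound when $|\ell|>N^{1/5}$, and the second otherwise. For large $N$, this gives
\begin{equation}\label{eq:nonres}
\langle m\theta_*+nt^*\rangle\ge c|\ell|^{-11}.
\end{equation}

\emph{Step 3: approaching the resonance.} Let $i_0:=\lfloor\frac12\log_2N\rfloor$ and $i_1:=N^A$, with $A$ from Proposition \ref{prop:pole}. Put $t_{i_0}:=\sigma$. For $i>i_0$, choose $t_i\in[t^*,t^*+2^{-i}]$ by Lemma \ref{lem:dioph}, with $\alpha=\theta_*$. Set
\[
\eps_i:=2^{1-i},\qquad\delta_i:=i^{-2},\qquad s_{i_0}:=s,\qquad s_{i+1}:=s_i-5\delta_i .
\]
Let $N$ be large. Then for all $i\ge i_0$, the parameter $t_i$ is good, $|t_{i+1}-t_i|\le\eps_i$, and $s_i>s/2$. Moreover, $L_{t_{i+1}}$ is $\gamma_0\eps_i$-Diophantine for an absolute constant $\gamma_0$.

We claim the following, for $N$ large and $i_0\le i<i_1$:
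\begin{equation}\label{eq:claim}
\text{if $X_{s_i}\subset\cD_{t_i}$ and \eqref{eq:violate} fails at $t_i$, then $X_{s_{i+1}}\subset\cD_{t_{i+1}}$.}
\end{equation}
We apply Proposition \ref{prop:cont} on $X_{s_i}$, with $t=t_i$, $t'=t_{i+1}$, $\eps=\eps_i$, $\delta=\delta_i$ and $M=R$. It suffices to show that $\|\cS g\|_{s_i-2\delta_i}\le i^{-16}/C_0$. We split the terms of $\cS g$ into three groups, and estimate them using \eqref{eq:cauchy} and the bound $\|g\|_{s_i-\delta_i}\le Ci^2\eps_i$.

(a) \emph{Terms with $|k|>i^3$.} As $|d_{k,j}|\ge\gamma_0\eps_i|k|^{-3}$, they contribute at most
\[
Ci^2\sum_{n>i^3}n^4e^{-cn/i^2}\le Ci^{12}e^{-ci/2}.
\]

(b) \emph{Non-resonant terms with $|k|\le i^3$.} Since $|t_{i+1}-t^*|\le2^{-i}$, the bound \eqref{eq:nonres} shows that their divisors are at least $ci^{-33}$. There are at most $Ci^6$ of them, so they contribute at most $Ci^{41}2^{-i}$.

(c) \emph{Resonant terms with $|k|\le i^3$.} Here we use the failure of \eqref{eq:violate} to prove that
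\begin{equation}\label{eq:E}
|E_{k,j}|\,Q^k\le C\eps_i .
\end{equation}
If $P_2>0$, then $\Phi_{t_i}$ converges on the open polydisk with radii $P$. By \eqref{eq:bounded} and \eqref{eq:det}, $|E|\le C\eps_i$ on the closed polydisk with radii $Q$, which gives \eqref{eq:E}. If $P_2=0$, then $r(t_i)\ge P_1$. By \eqref{eq:det}, the second component of $E(z,0)$ equals
\[
\det\big(\phi_{t_i}'(\mu_*z),\ (f_{t_{i+1}}-f_{t_i})(\phi_{t_i}(z))\big).
\]
This function is holomorphic on $\D_{P_1}$ and bounded by $C\eps_i$ on $\overline\D_{Q_1}$. This gives \eqref{eq:E} for the only resonant index.

Now \eqref{eq:gain}, \eqref{eq:E} and Proposition \ref{prop:cont}(1) yield
\[
|g_{k,j}|\,\|\zeta^k\|_{s_i-2\delta_i}\le C\eps_i(\kappa^N+i^{10}\eps_i).
\]
The divisors are at least $\gamma_0\eps_ii^{-9}$. So this group contributes at most $Ci^{15}(\kappa^N+i^{10}2^{-i})$.

Since $N\ge i^{1/A}$, all three bounds decay faster than any power of $i$. Since $i\ge i_0$, and $i_0\to\infty$ as $N\to\infty$, this proves \eqref{eq:claim}.

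\emph{Step 4: conclusion.} Suppose that \eqref{eq:violate} fails at $t_i$ for all $i_0\le i<i_1$. Then $X_{s/2}\subset\cD_{t_{i_1}}$ by \eqref{eq:claim}. Hence, by \eqref{eq:bounded},
\[
|\Phi_{t_{i_1},k^*}|\le R\,(2/s)^{N+1}.
\]
For large $N$, this contradicts Proposition \ref{prop:pole}.

So there is a first $i<i_1$ such that \eqref{eq:violate} holds at $t_i$. By \eqref{eq:claim}, $X_{s/2}\subset\cD_{t_i}$. Finally, $|t_i-\sigma|\le2^{1-i_0}$, which tends to zero as $N\to\infty$.
\end{proof}

\subsection{The boundary of the golden-mean Siegel disk can be smooth}

\begin{proof}[Proof of part (2) of the Main Theorem]
Let $\sigma_0$ be any good parameter, and let $I_0$ be a small compact interval centered at $\sigma_0$. We will find the required parameter in $I_0$. Dilations commute with $L_t$, so we may shrink $D$ and assume that $X:=\overline D\subset\cD_{\sigma_0}$. Since $D$ is open and complete, it is the interior of $X$.

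\emph{Construction of the parameter.} Let $P^{(1)},P^{(2)},\dots$ be the points outside $X$ with rational coordinates $P_1>0$, $P_2\ge0$. Let $\beta_1,\beta_2,\dots$ be the parameters $t$ for which $1,\theta_*,t$ are rationally dependent. For $j\ge1$, we construct good parameters $\sigma_j$ and compact intervals $I_j\subset I_{j-1}$, centered at $\sigma_j$ and of length at most $2^{-j}$, such that:
\begin{enumerate}
\item[(i)] $X\subset\cD_{\sigma_j}$;
\item[(ii)] all derivatives of $\Phi_{\sigma_j}-\Phi_{\sigma_{j-1}}$ of orders $0,\dots,j$ are bounded by $2^{-j}$ on $X$;
\item[(iii)] $\beta_j\notin I_j$, and \eqref{eq:violate} holds with $P=P^{(j)}$ for all non-resonant $t\in I_j$.
\end{enumerate}
To do so, apply Proposition \ref{prop:cut} to $\sigma_{j-1}$ and $P^{(j)}$. The resulting maps $\Phi_t$ are bounded by $R$ on a fixed neighbourhood of $X$, and their coefficients converge to those of $\Phi_{\sigma_{j-1}}$ as $t\to\sigma_{j-1}$. By Montel's theorem, (ii) holds for $\sigma_j:=t$ if $t$ is close enough to $\sigma_{j-1}$. Since \eqref{eq:violate} is an open condition, (iii) holds if $I_j$ is short enough.

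Let $\sigma:=\lim\sigma_j$, and drop the index $\sigma$ from $f$, $L$ and $\Phi$. By (iii), the powers of $L$ are dense in the group $\mathbb T^2$ of diagonal unitary matrices. In particular, $\sigma$ is non-resonant. By (ii), $\Phi=\lim\Phi_{\sigma_j}$ on $D$, and $\Phi$ extends continuously to $X$ together with all of its derivatives.

By (iii), \eqref{eq:bounded} and the Cauchy inequalities, no $P^{(j)}$ lies in $\cD_\sigma$. Hence $\cD_\sigma=D$. In the same way, the points $P^{(j)}$ with $P_2=0$ show that $r(\sigma)=\max_X|z|$. So the Siegel disk is $\Phi(D\cap\{w=0\})$.

\emph{Injectivity.} Suppose that $\Phi(\zeta)=\Phi(\zeta')$, where $\zeta,\zeta'\in X$. By iteration and continuity, $\Phi(\tau\zeta)=\Phi(\tau\zeta')$ for all $\tau\in\mathbb T^2$. Comparing the Fourier coefficients in $\tau$ at the frequencies $e_1$ and $e_2$, we get $\zeta=\zeta'$. Also, \eqref{eq:det} holds on $X$ by continuity. Thus $\Phi$ is a homeomorphism of $X$ onto its image, and $\partial\Delta$ is a $C^\infty$ Jordan curve.

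\emph{The image is the whole Siegel domain.} The open connected set $\Phi(D)$ is contained in $\Omega$. Suppose that it is not equal to $\Omega$. Then $\Phi(\zeta)\in\Omega$ for some $\zeta\in\partial D$. Let $T:=\mathbb T^2\zeta$. The set $T\cap\Phi^{-1}(\Omega)$ is non-empty, open in $T$ and $L$-invariant. Hence $\Phi(T)\subset\Omega$.

The averages $\frac1n\sum_{j<n}L^{-j}f^j$ form a normal family on $\Omega$. Let $\Psi$ be one of their limits. By non-resonance, $\Psi\circ\Phi=\id$ on $D$. By continuity, the same holds on $T$, and $\det D\Psi=1$ on $\Phi(T)$. So $\Psi$ is injective on a neighbourhood of the compact set $\Phi(T)$. Its inverse is holomorphic on a connected Reinhardt neighbourhood $V$ of $T$, and agrees with $\Phi$ on $V\cap D$ if $V$ is small.

Thus $\Phi$ extends holomorphically to the Reinhardt domain $D\cup V$, and its Taylor series converges there. This contradicts $\cD_\sigma=D$. Therefore $\Omega=\Phi(D)$ and $\overline\Omega=\Phi(\overline D)$.
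\end{proof}

\begin{thebibliography}{GaRY}

\bibitem[Ar]{Ar} V. I. Arnold, \emph{Geometrical methods in the theory of ordinary differential equations}, 2nd ed., Springer, 1988.

\bibitem[ABC1]{ABC1} A. Avila, X. Buff, A. Ch\'eritat, \emph{Siegel disks with smooth boundaries}, Acta Math. 193 (2004), 1--30.

\bibitem[ABC2]{ABC2} A. Avila, X. Buff, A. Ch\'eritat, \emph{Smooth Siegel disks everywhere}, Ast\'erisque 416 (2020).

\bibitem[BBD]{BBD} D. Barrett, E. Bedford, J. Dadok, \emph{$T^n$-actions on holomorphically separable complex manifolds}, Math. Z. 202 (1989), 65--82.

\bibitem[Be]{Be} E. Bedford, \emph{Problems on complex H\'enon maps 1. Fatou components: volume preserving case}, \texttt{www.math.stonybrook.edu/\textasciitilde ebedford/Problems1.pdf}.

\bibitem[BK]{BK} E. Bedford, K. Kim, \emph{No smooth Julia sets for polynomial diffeomorphisms of $\C^2$ with positive entropy}, J. Geom. Anal. 27 (2017).

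\bibitem[BS]{BS} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. II: Stable manifolds and recurrence}, J. Amer. Math. Soc. 4 (1991), 657--679.

\bibitem[FM]{FM} S. Friedland, J. Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem[GaRY]{GaRY} D. Gaidashev, R. Radu, M. Yampolsky, \emph{Renormalization and Siegel disks for complex H\'enon maps}, J. Eur. Math. Soc. 23 (2021), 1053--1073.

\bibitem[Ge]{Ge} A. O. Gelfond, \emph{Transcendental and algebraic numbers}, Dover, 1960.

\bibitem[Gh]{Gh} \'E. Ghys, \emph{Transformations holomorphes au voisinage d'une courbe de Jordan}, C. R. Acad. Sci. Paris 298 (1984), 385--388.

\bibitem[LRT]{LRT} M. Lyubich, R. Radu, R. Tanase, \emph{Hedgehogs in higher dimensions and their applications}, arXiv:1611.09840.

\bibitem[PM]{PM} R. P\'erez-Marco, \emph{Siegel disks with smooth boundaries}, preprint, 1997.

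\bibitem[Wa]{Wa} M. Waldschmidt, \emph{Transcendence measures for exponentials and logarithms}, J. Austral. Math. Soc. Ser. A 25 (1978), 445--465.

\bibitem[YY]{YY} M. Yampolsky, J. Yang, \emph{The boundaries of golden-mean Siegel disks in the complex quadratic H\'enon family are not smooth}, arXiv:1609.02600.

\bibitem[Ya]{Ya} J. Yang, \emph{Renormalization in the golden-mean semi-Siegel H\'enon family: non-quasisymmetry}, arXiv:1905.03357.

\end{thebibliography}

\end{document}
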